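# Precise hole probabilities for determinantal point processes in smooth planar domains

Claude

*Autonomous unpublished manuscript*

## Abstract

Let $\mathcal X_\infty^{(\alpha)}$, $\alpha>0$, be the determinantal point process with the Mittag-Leffler kernel; $\alpha=2$ is the infinite Ginibre ensemble. Adhikari found the leading term of $\log\mathbf P[\mathcal X_\infty^{(\alpha)}(rU)=0]$ as $r\to\infty$. Further terms have been available only for circular sets $U$. Let $U$ be any bounded open set with smooth boundary, the boundary avoiding the origin if $\alpha\ne2$. With $N=r^\alpha$, we prove that
$$
\log\mathbf P[\mathcal X_\infty^{(\alpha)}(rU)=0]=-C_1N^2-C_2N\log N+C_3N+C_4\sqrt N+C_5\log N+C_6+\log\Theta(\xi_N)+O(N^{-1/2}).
$$
The constants $C_1,\dots,C_5$, the Riemann theta function $\Theta$ and its argument $\xi_N$ are explicit. They involve the entropy of the balayage measure, a weighted perimeter and the Euler characteristic of $U$. For simply connected domains containing the origin we also find $C_6$. The same expansion holds for the finite ensembles.

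## Notation

| Symbol | Meaning |
|---|---|
| $m$, $\mathbb D$ | Lebesgue measure on $\mathbb C$, the unit disk |
| $Q(z)$ | $\lvert z\rvert^\alpha$ |
| $\Gamma$, $\Omega$ | $\partial U$, oriented with $U$ on its left, and $\mathbb C\setminus\overline U$ |
| $s$, $n$, $\tau=in$ | arclength, outward unit normal and unit tangent on $\Gamma$ |
| $\kappa$ | curvature of $\Gamma$, equal to $1$ for $U=\mathbb D$ |
| $\chi$ | Euler characteristic of $U$, so that $\int_\Gamma\kappa\,ds=2\pi\chi$ |
| $X_s$, $X_n$ | tangential and normal derivatives of $X$ on $\Gamma$ |
| $A^\infty(U)$ | holomorphic functions on $U$ that are smooth on $\overline U$ |
| $\mathcal S[X]$ | $X_{ss}-\frac12X_s^2$ |
| $\mathcal L[X]$ | $\int_\Gamma X(X_n+2\kappa)\,ds$ |

## 1. Introduction

### 1.1 Basic notions and definitions

Fix $\alpha>0$. For $k\ge1$, let $\psi_k$ be the function $z^{k-1}e^{-|z|^\alpha/2}$ normalized in $L^2(m)$. The determinantal processes with kernels
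$$
\sum_{k=1}^N\psi_k(z)\overline{\psi_k(z')}\qquad\text{and}\qquad\sum_{k=1}^\infty\psi_k(z)\overline{\psi_k(z')}
$$
are denoted by $\mathcal X_N^{(\alpha)}$ and $\mathcal X_\infty^{(\alpha)}$. The hole probability of a set is the probability that the process has no point in it.

A nonempty bounded open set $U$ is a **smooth hole** if $\overline U$ is a $C^\infty$ manifold with boundary $\Gamma$, and $0\notin\Gamma$ when $\alpha\ne2$. It need not be connected or simply connected.

### 1.2 A brief survey of earlier results

- Adhikari and Reddy [AR] for $\alpha=2$, and Adhikari [A1, A2] for general $\alpha$, proved for wide classes of open sets $U\subset(2/\alpha)^{1/\alpha}\mathbb D$ that
$$
\log\mathbf P[\mathcal X_\infty^{(\alpha)}(rU)=0]=-\big(R_U^{(\alpha)}-R_\emptyset^{(\alpha)}\big)r^{2\alpha}+o(r^{2\alpha}).\tag{1.1}
$$
Here $R_U^{(\alpha)}$ is the least weighted logarithmic energy of a probability measure on $U^c$.

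- Forrester [Fo] found four terms for a disk in the Ginibre ensemble. Charlier [C1] reached the constant term for unions of centered disks and annuli, for all $\alpha$, and discovered oscillations given by the Jacobi theta function. For radial hard walls, Shen and Forrester [SF] interpret part of the term of order $N$ as an edge entropy.

- Charlier [C2] obtained the leading term for general potentials and temperatures. He notes there that no subleading term seems to be known without rotational symmetry, even in the determinantal case.

- The kernel near a circular hard wall was expanded by Ameur, Charlier and Cronvall [ACC]. For a general analytic wall, Cronvall and Wennman [CW] found its scaling limit. Their result contains the leading term of our Lemma 4.1 for such walls.

- Precise free energy asymptotics without symmetry are known for a gas inside a Jordan domain with no external field [JV] and for a gas on a curve [JW]. The physics papers [JMP] and [ZW] predict topological logarithms and conformal functionals in Coulomb free energies.

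### 1.3 Description of the problem and proof techniques

**Question.** *What is the $o(r^{2\alpha})$ in (1.1) when $U$ has no symmetry?*

Theorem 3.1 answers this for all smooth holes, with an error that tends to zero. It therefore gives the asymptotics of the probability itself. We make no claim about sets with corners.

For circular sets the hole probability is a product of incomplete gamma functions. In its place we use a variational formula of Hadamard type: when $\Gamma$ moves, the logarithmic derivative of the hole probability is an integral of the conditional density of points on $\Gamma$.

We express this density through two operators on $\Gamma$. The first is a magnetic Dirichlet-to-Neumann operator for $\Omega$, which has a local expansion. The second is a Szegő projection for $U$, which carries the global information. When $\Gamma$ is parametrized by balayage mass, their commutator stays bounded as $N\to\infty$. This gives the density up to $O(N^{-1/2})$, and we then integrate along dilations.

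The energy identity (6.1) is the one underlying Hörmander's $\bar\partial$-estimate [Hö]. The formula for the Szegő kernel is due to Fay [Fa]; see also Hejhal [He]. Magnetic Dirichlet-to-Neumann operators in strong fields are studied in [HKN], and parametrization by equilibrium mass is used in [JW].

### 1.4 Plan of the paper

Section 2 introduces the objects in the expansion. Section 3 states the theorems and deduces them from a variational lemma. Section 4 deduces that lemma from the expansion of the boundary density. Section 5 proves this expansion from three lemmas on the exterior problem, which are proved in Section 6.

## 2. Balayage measures and Szegő kernels

### 2.1 Preliminaries

Let $U$ be a smooth hole. Put
$$
b=\tfrac14\Delta Q=\tfrac{\alpha^2}{4}|z|^{\alpha-2},\qquad\eta=\tfrac12\log b,\qquad d\mu=\tfrac1\pi b\,dm.
$$
Note that $\eta$ is harmonic near $\Gamma$.

Let $H$ be harmonic in $U$ with $H=Q$ on $\Gamma$, and let $u=H-Q$. Define
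$$
\beta=-\tfrac12u_n,\qquad d\nu=\tfrac1{2\pi}\beta\,ds.
$$
The function $\beta$ is smooth, and it is positive by Hopf's lemma. Green's formula gives $\int_UX\,d\mu=\int_\Gamma X\,d\nu$ for harmonic $X$. Thus $\nu$ is the **balayage measure** of $\mu|_U$. Let $\ell$ be the harmonic extension of $\log\beta$ to $U$.

Each component of $U$ has one outer boundary curve. Call the remaining boundary curves $\Gamma_1,\dots,\Gamma_{\mathsf g}$, and let $\omega=(\omega_1,\dots,\omega_{\mathsf g})$ be their harmonic measures in $U$. For harmonic $\varphi$, set
$$
P_{jk}=\int_U\nabla\omega_j\cdot\nabla\omega_k\,dm,\qquad
\Theta(\xi)=\sum_{k\in\mathbb Z^{\mathsf g}}e^{-\frac\pi2k\cdot Pk+2\pi ik\cdot\xi},\qquad
\xi(\varphi)=\Big(\frac1{4\pi}\int_{\Gamma_j}\varphi_n\,ds\Big)_{j\le\mathsf g}.
$$
If $\mathsf g=0$, then $\Theta=1$. Poisson summation shows that $\Theta>0$ on $\mathbb R^{\mathsf g}$. We write $\vartheta=\log\Theta$ and denote partial derivatives of $\Theta$ and $\vartheta$ by subscripts.

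**Fact 2.1** ([Fa], Chapter VI). *Let $\xi\in\mathbb R^{\mathsf g}$. Consider the Hardy space, with respect to $ds$, of multivalued holomorphic functions on $U$ that are multiplied by $e^{-2\pi i\xi_j}$ along $\Gamma_j$. Its reproducing kernel $S_\xi(z,z')$ is smooth in $\xi$ and in $z,z'\in\overline U$, away from the boundary diagonal. For $z'\in\Gamma$ and $z\in\overline U$ near $z'$,*
$$
S_\xi(z,z')=\frac{\tau(z')}{2\pi i(z'-z)}\cdot\frac{\Theta\big(\xi+\int_{z'}^z\partial\omega\,dz\big)}{\Theta(\xi)}\,\big(1+(z-z')^2T(z,z')\big).
$$
*The function $T$ is independent of $\xi$, holomorphic near the diagonal of $U\times U$, and smooth up to the boundary.*

This is Fay's formula on the Schottky double of each component, with the prime form written in the coordinate $z$. We take the $\Gamma_j$ as $b$-cycles, so the period matrix is $iP/2$. The formula passes from analytic to smooth boundaries by a conformal map.

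### 2.2 The Szegő kernel near the diagonal

If $\phi$ is a function of $s$ with $\phi_s=e^X$, Taylor's formula gives
$$
\frac{\sqrt{\phi_s(s)\phi_s(s')}}{\phi(s)-\phi(s')}=\frac1{s-s'}\Big(1+\frac{\mathcal S[X]}{12}(s-s')^2+O(|s-s'|^3)\Big).\tag{2.1}
$$
Let $\varphi$ be real, harmonic in $U$ and smooth on $\overline U$. Let $\Pi_\varphi$ be the orthogonal projection of $L^2(ds)$ onto the closure of $\{nfe^{-\varphi/2}:f\in A^\infty(U)\}$.

**Lemma 2.2.** *Near the diagonal, the kernel of $\Pi_\varphi$ is*
$$
\frac{i}{2\pi(s-s'+i0)}\exp\Big\{\frac i2\int_{s'}^s(\varphi_n+\Xi_n+\kappa)\,ds+d(s)(s-s')^2+O(|s-s'|^3)\Big\},
$$
*where, with the derivatives of $\vartheta$ evaluated at $\xi(\varphi)$,*
$$
\Xi=\sum_j\vartheta_j\omega_j,\qquad d=\mathfrak s-\frac{\kappa^2}{24}-\frac18\sum_{j,k}\vartheta_{jk}\,\omega_{j,n}\omega_{k,n}.
$$
*The real function $\mathfrak s$ depends only on $U$, and $\int_\Gamma(z\cdot n)\,\mathfrak s\,ds=\pi\chi/6$.*

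*Proof.* Let $\tilde\varphi$ be the harmonic conjugate of $\varphi$. The functions $fe^{-(\varphi+i\tilde\varphi)/2}$ have multipliers $e^{-2\pi i\xi_j(\varphi)}$. So the kernel is
$$
n(z)\overline{n(z')}\,e^{i(\tilde\varphi(z)-\tilde\varphi(z'))/2}S_{\xi(\varphi)}(z,z').
$$
On $\Gamma$ we have $\tilde\varphi_s=\varphi_n$, $\partial\omega\,dz=\frac i2\omega_n\,ds$ and $\tau_s=i\kappa\tau$. Fact 2.1, together with (2.1) for $\phi=z(s)$, gives the formula with
$$
\mathfrak s=\tfrac1{12}(\kappa^2+i\kappa_s)+\tau^2T(z,z).
$$
This is real because the kernel is Hermitian. By Cauchy's theorem,
$$
0=\operatorname{Re}\Big(i\oint_\Gamma zT(z,z)\,dz\Big)=\int_\Gamma\Big[(z\cdot n)\Big(\mathfrak s-\frac{\kappa^2}{12}\Big)+(z\cdot\tau)\frac{\kappa_s}{12}\Big]ds.
$$
Integrating the last term by parts, with $(z\cdot\tau)_s=1-\kappa\,z\cdot n$, gives the final assertion. ∎

## 3. Hole probabilities in smooth domains

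Let $\Psi(t)=(2\pi)^{-1/2}\int_t^\infty e^{-y^2/2}dy$. The following constant appears in [Fo]:
$$
\mathfrak c=\int_{-\infty}^0\log\Psi(t)\,dt+\int_0^\infty\Big(\log\Psi(t)+\frac{t^2}2+\log(t\sqrt{2\pi})\Big)dt.
$$
Write $F_N(U)=\log\mathbf P[\mathcal X_\infty^{(\alpha)}(N^{1/\alpha}U)=0]$ and $\xi_N=N\xi(H)+\xi(\ell)$.

**Theorem 3.1.** *Let $\alpha>0$ and let $U$ be a smooth hole. There is a real constant $C_6=C_6(U)$ such that, as $N\to\infty$ through real values,*
$$
F_N(U)=-C_1N^2-C_2N\log N+C_3N+C_4\sqrt N+C_5\log N+C_6+\log\Theta(\xi_N)+O(N^{-1/2}),
$$
*where*
$$
\begin{aligned}
C_1&=\frac12\Big(\int_\Gamma Q\,d\nu-\int_UQ\,d\mu\Big),\qquad C_2=\frac{\mu(U)}2,\\
C_3&=\Big(1-\frac{\log2\pi}2\Big)\mu(U)+\frac12\int_U\log b\,d\mu-\int_\Gamma\log\beta\,d\nu,\\
C_4&=\frac{\mathfrak c}{2\pi}\int_\Gamma\sqrt b\,ds,\qquad C_5=\frac\chi3-\frac{(\alpha-2)^2}{24\alpha}\mathbf 1_{\{0\in U\}}.
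\end{aligned}
$$

To describe the constant term, put
$$
\mathcal W(U)=\frac1{2\pi}\int_\Gamma\frac b\beta\,ds+\frac{\mathcal L[\ell]}{8\pi}-\frac{\mathcal L[\eta]}{12\pi}.
$$

**Theorem 3.2.** *Let the smooth hole $U$ be a simply connected domain containing $0$. Let $f:U\to\mathbb D$ be a conformal bijection with $f(0)=0$, and let $\sigma=\log|f'|$. Then*
$$
C_6(U)=C_6(\mathbb D)+\mathcal W(U)-\mathcal W(\mathbb D)-\frac{\mathcal L[\sigma]}{24\pi}.
$$

**Corollary 3.3.** *If $\overline U\subset(2/\alpha)^{1/\alpha}\mathbb D$, the expansion of Theorem 3.1 also holds for $\log\mathbf P[\mathcal X_N^{(\alpha)}(N^{1/\alpha}U)=0]$, with the same constants.*

**Remark 3.4.**

1. By [A1, Chapter 2], $C_1=R_U^{(\alpha)}-R_\emptyset^{(\alpha)}$ when $U\subset(2/\alpha)^{1/\alpha}\mathbb D$. So the first term is (1.1).
2. For $U=\mathbb D$ we get $C_1=\frac\alpha8$, $C_2=\frac\alpha4$, $C_3=\frac12+\frac\alpha4(1-\log2\pi)$, $C_4=\frac\alpha2\mathfrak c$ and $C_5=-\frac{\alpha^2-12\alpha+4}{24\alpha}$. These agree with [C1]. For a centered annulus, $\log\Theta(\xi_N)$ is the oscillating term of [C1]. Our proofs do not use that paper.
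3. The number $C_6(\mathbb D)$ can be read off from [C1]. Thus Theorem 3.2 makes every term explicit. For $\alpha=2$, translation invariance removes the condition $0\in U$.

**Example 3.5.** Let $\alpha=2$ and let $U$ be an ellipse with semi-axes $A$ and $B$. Then $u=\frac{2A^2B^2}{A^2+B^2}\big(1-\frac{x^2}{A^2}-\frac{y^2}{B^2}\big)$. At the point $z(t)=A\cos t+iB\sin t$ we have $\beta=\frac{2AB}{A^2+B^2}|z'(t)|$. Using the Fourier series of $\log|z'(t)|$, we obtain
$$
\begin{aligned}
\log\mathbf P[\mathcal X_\infty^{(2)}(rU)=0]={}&-\frac{(AB)^3}{2(A^2+B^2)}r^4-AB\,r^2\log r\\
&+AB\Big(1-\log\frac{\sqrt{2\pi}\,AB(A+B)}{A^2+B^2}-\frac{(A-B)^2}{2(A^2+B^2)}\Big)r^2\\
&+\frac{\mathfrak c\,\mathrm{length}(\Gamma)}{2\pi}\,r+\frac23\log r+C_6+O(r^{-1}).
\end{aligned}
$$

Both theorems come from the next lemma. Put
$$
\mathcal F_N(U)=-C_1N^2-C_2N\log N+C_3N+C_4\sqrt N+\vartheta(\xi_N).
$$

**Lemma 3.6.** *There is an absolute constant $c_0$ with the following property. Let $U_t$, for $t$ in a compact interval, be a smooth family of smooth holes with outward normal velocity $V$. Then, uniformly in $t$,*
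$$
\frac d{dt}\big(F_N-\mathcal F_N-\mathcal W\big)(U_t)=\frac1\pi\int_\Gamma V\big(\mathfrak s-c_0(\eta_n+\kappa)^2\big)ds-\frac{d\xi(H)}{dt}\cdot\nabla G(\xi_N)+O(N^{-1/2}).
$$
*Here $G$ is a smooth function on $\mathbb R^{\mathsf g}/\mathbb Z^{\mathsf g}$ that depends only on $\alpha$ and $U_t$.*

We first prove the theorems from this lemma. Along the way we show that $c_0=0$.

*Proof of Theorem 3.1.* Take $U_t=e^tU$, so that $V=z\cdot n$. At corresponding points, $H$, $\beta$ and $b$ are multiplied by $e^{\alpha t}$, $e^{(\alpha-1)t}$ and $e^{(\alpha-2)t}$. The matrix $P$ and the vector $\xi(\ell)$ do not change. Hence
$$
F_N(U_t)=F_{Ne^{\alpha t}}(U),\qquad\mathcal F_N(U_t)=\mathcal F_{Ne^{\alpha t}}(U).
$$
Since $\int_\Gamma\ell_n\,ds=0$ and $\int_\Gamma\eta_n\,ds=\pi(\alpha-2)\mathbf 1_{\{0\in U\}}$, we also have
$$
\frac d{dt}\mathcal W(U_t)=\frac{(\alpha-1)\chi}2-\frac{(\alpha-2)\chi}6-\frac{(\alpha-2)^2}{24}\mathbf 1_{\{0\in U\}}=\alpha C_5-\frac\chi6.
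$$
By Lemma 3.6 at $t=0$ and Lemma 2.2,
$$
\frac d{dN}(F_N-\mathcal F_N)(U)=\frac{C_5'}N-\frac1N\frac d{dN}G(\xi_N)+O(N^{-3/2}),
$$
where
$$
C_5'=C_5-\frac{c_0}{\pi\alpha}\int_\Gamma(z\cdot n)(\eta_n+\kappa)^2ds.
$$
As $G$ is bounded, integration by parts shows that the integral over $[N,\infty)$ of the term containing $G$ converges and is $O(1/N)$. Therefore
$$
F_N(U)-\mathcal F_N(U)=C_5'\log N+C_6+O(N^{-1/2})
$$
for some constant $C_6$.

**Value of $c_0$.** Take $\alpha=2$ and $U$ convex, so that $\eta=0$. Both $F_N(U)$ and $\mathcal F_N(U)$ are invariant under translations of $U$, and hence so is $C_5'$. This forces $c_0\int_\Gamma n\kappa^2ds=0$.

Choose the closed convex curve whose radius of curvature at the normal $e^{i\phi}$ is $R(\phi)=1+\varepsilon(\cos2\phi+\cos3\phi)$. Then
$$
\int_\Gamma n\kappa^2ds=\int_0^{2\pi}\frac{e^{i\phi}}{R(\phi)}\,d\phi=\pi\varepsilon^2+O(\varepsilon^3),
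$$
which is nonzero for small $\varepsilon>0$. So $c_0=0$ and $C_5'=C_5$. ∎

*Proof of Theorem 3.2.* The domains $t^{-1}f^{-1}(t\mathbb D)$, $0<t\le1$, extend smoothly to a centered disk at $t=0$. Followed by a dilation, they join $U$ to $\mathbb D$ through simply connected smooth holes containing $0$. Integrate Lemma 3.6 along this path and let $N\to\infty$. Since $\mathsf g=0$, it is enough to show that
$$
\frac d{dt}\mathcal L[\sigma]=-24\int_\Gamma V\mathfrak s\,ds.\tag{3.1}
$$

Write $f=e^{i\phi}$ on $\Gamma$. Then $\phi_s=e^\sigma=\sigma_n+\kappa$. The Szegő kernel is $\sqrt{f'(z)\overline{f'(z')}}\big/\big(2\pi(1-f(z)\overline{f(z')})\big)$. Comparing its modulus with Lemma 2.2 by means of (2.1) gives
$$
24\,\mathfrak s=e^{2\sigma}+\kappa^2+2\mathcal S[\sigma].
$$
Differentiating $\int_\Gamma e^\sigma ds=2\pi$ gives $\int_\Gamma e^\sigma\partial_t\sigma\,ds=-\int_\Gamma Ve^{2\sigma}ds$. Substituting these identities in the elementary formula (4.5) below gives (3.1). ∎

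*Proof of Corollary 3.3.* We use the comparison with a disk from [A1, Chapter 4]. Choose $\varrho<(2/\alpha)^{1/\alpha}$ with $U\subset\varrho\mathbb D$. Let $\mathsf G_k$ be the Gram matrix of $\psi_1,\dots,\psi_k$ on the complement of $N^{1/\alpha}U$. Then $\det\mathsf G_k$ is the hole probability of this set for $\mathcal X_k^{(\alpha)}$, and it tends to $e^{F_N(U)}$ as $k\to\infty$.

The monomials are orthogonal outside any centered disk. So, for $k>N$,
$$
1\ge\frac{\det\mathsf G_k}{\det\mathsf G_{k-1}}=\min_{x_k=1}\langle\mathsf G_kx,x\rangle\ge\mathbf P\big[\mathrm{Gamma}(2k/\alpha,1)>N\varrho^\alpha\big]\ge1-e^{-ck},
$$
by Chernoff's bound. Taking the product over $k>N$ gives $\log\det\mathsf G_N=F_N(U)+O(e^{-cN})$. ∎

## 4. Variation of the hole probability

Let $\mathcal A$ be the space of functions $fe^{-NQ/2}\in L^2(m)$ with $f$ entire, and let $k_z$ be its reproducing kernel. The operator $K_U=\int_Uk_z\otimes k_z^*\,dm(z)$ is of trace class, and $F_N(U)=\log\det(I-K_U)$.

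No nonzero element of $\mathcal A$ vanishes on $\Omega$. Hence $\|K_U\|<1$, and the $L^2(\Omega)$ norm is an equivalent norm on $\mathcal A$. Differentiating the determinant gives
$$
\frac d{dt}F_N(U_t)=-\int_\Gamma V\rho_N\,ds,\qquad
\rho_N(z)=\langle(I-K_U)^{-1}k_z,k_z\rangle=\sup_{0\ne\psi\in\mathcal A}\frac{|\psi(z)|^2}{\|\psi\|_\Omega^2}.\tag{4.1}
$$

Parametrize $\Gamma$ by $d\theta=\beta\,ds$, and identify $L^2(d\theta)$ with $L^2(ds)$ through $g\mapsto\sqrt\beta\,g$. From now on, kernels and inner products on $\Gamma$ refer to $d\theta$ unless stated otherwise. The projection $\Pi=\Pi_{NH+\ell}$ then has as its range the closure of $\{n\beta^{-1}fe^{-NQ/2}:f\in A^\infty(U)\}$. Put
$$
D_\theta=-i\partial_\theta,\qquad\mathsf D=D_\theta-\frac{NH_n}{2\beta},\qquad q_0=\frac b{\beta^2},\qquad L=q_0-\mathsf D.
$$
Take $\Xi$ and $d$ at $\xi=\xi_N$, and set $X=\ell+\Xi$ and $Y=b/\beta$. Define
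$$
\begin{aligned}
E_0&=Y^2-Y(\eta_n+\kappa)+\big(\tfrac1{12}+c_0\big)(\eta_n+\kappa)^2+\tfrac16\big(\mathcal S[\ell]-\mathcal S[\eta]\big),\\
E_1&=-\tfrac12Y(X_n+\kappa)+\tfrac18(X_n+\kappa)^2+\tfrac1{12}\mathcal S[\ell]-d.
\end{aligned}
$$
The absolute constant $c_0$ is defined in the proof of Lemma 5.3.

On an arc of $\Gamma$, conjugation by $\exp(\frac{iN}2\int H_n\,ds)$ turns $\mathsf D$ into $D_\theta$. We call this the **local gauge**. Let $\delta=\theta-\theta'$. By Lemma 2.2 and (2.1), the kernel of $\Pi$ in the local gauge is
$$
\frac i{2\pi(\delta+i0)}\exp\Big\{i\int_{\theta'}^\theta\frac{X_n+\kappa}{2\beta}\,d\theta+\frac{d-\mathcal S[\ell]/12}{\beta^2}\,\delta^2+O(|\delta|^3)\Big\}=\frac i{2\pi(\delta+i0)}+\mathsf R(\theta,\theta'),
$$
with $\mathsf R$ smooth. Expanding the exponential gives
$$
2\pi\beta^2\,\mathsf R(\theta,\theta)=-\tfrac12\beta(X_n+\kappa),\qquad2\pi\beta^2\operatorname{Re}(L\mathsf R)(\theta,\theta)=E_1,\tag{4.2}
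$$
where $L$ acts on the first variable.

**Lemma 4.1.** *The operator $(1-\Pi)L\Pi$ has a smooth kernel. Uniformly on $\Gamma$ and in compact smooth families of smooth holes,*
$$
\begin{aligned}
\pi\rho_N={}&\frac{\beta^2N^2}2+\frac{Nb}2\log\frac{2\pi N\beta^2}b-\frac{N\beta}2(X_n+\kappa)-\frac{\mathfrak c}2\sqrt{Nb}\,(\eta_n+\kappa)\\
&+E_0+E_1-2\pi\beta^2\operatorname{Re}\big[(1-\Pi)L\Pi\big](\theta,\theta)+O(N^{-1/2}).
\end{aligned}\tag{4.3}
$$

We prove this in Section 5. First we use it to prove Lemma 3.6.

*Proof of Lemma 3.6.* A dot denotes the derivative following the normal motion of $\Gamma$, and $\partial_t$ the derivative at a fixed point. Thus $\dot\ell=\partial_t\ell+V\ell_n$.

The harmonic function $w=\partial_tH=\partial_tu$ equals $2\beta V$ on $\Gamma$, and $\frac d{dt}\xi(H)=\xi(w)$. Since $u_{nn}=-4b+2\kappa\beta$ on $\Gamma$, we have
$$
(ds)^{\textstyle\cdot}=V\kappa\,ds,\qquad(\kappa\,ds)^{\textstyle\cdot}=-V_{ss}\,ds,\qquad\dot\beta=-\tfrac12w_n+V(2b-\kappa\beta).\tag{4.4}
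$$
For a family of harmonic functions $\varphi$, differentiating $\mathcal L[\varphi]=\int_U|\nabla\varphi|^2dm+2\int_\Gamma\kappa\varphi\,ds$ gives
$$
\frac d{dt}\mathcal L[\varphi]=\int_\Gamma V\big((\varphi_n+\kappa)^2-\kappa^2-2\mathcal S[\varphi]\big)ds+2\int_\Gamma(\varphi_n+\kappa)\,\partial_t\varphi\,ds.\tag{4.5}
$$
This also holds for $\varphi=\eta$, as one sees by removing a small fixed disk about $0$ when $0\in U$. Finally, Green's formula gives
$$
\int_\Gamma\Xi_n\varphi\,ds=4\pi\,\nabla\vartheta\cdot\xi(\varphi),\qquad\dot P_{jk}=-\int_\Gamma V\omega_{j,n}\omega_{k,n}\,ds.\tag{4.6}
$$
We now insert (4.3) in (4.1).

**The growing terms.** We have $C_1=\frac12\int_Uu\,d\mu$, and so $\dot C_1=\frac12\int_\Gamma w\,d\nu$. Using (4.4) and $\int_\Gamma\ell w_n\,ds=\int_\Gamma\ell_nw\,ds$, we get
$$
\begin{aligned}
\pi\dot C_1&=\tfrac12\int_\Gamma V\beta^2ds,\qquad\pi\dot C_2=\tfrac12\int_\Gamma Vb\,ds,\qquad\pi\dot C_4=\tfrac{\mathfrak c}2\int_\Gamma V\sqrt b\,(\eta_n+\kappa)\,ds,\\
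\pi\dot C_3&=-\int_\Gamma V\Big(\frac b2\log\frac{2\pi\beta^2}b-\frac\beta2(\ell_n+\kappa)\Big)ds.
\end{aligned}
$$
Also, $\frac N2\int_\Gamma V\beta\,\Xi_n\,ds=\pi N\nabla\vartheta\cdot\xi(w)$ by (4.6). So the first line of (4.3) accounts for all of $\pi\dot{\mathcal F}_N$ except the variation of $\pi\vartheta$ through $\xi(\ell)$ and $P$.

**The operator term.** It contributes $\pi\operatorname{Re}\operatorname{Tr}\big(w(1-\Pi)L\Pi\big)$ to $\pi\dot F_N$. Keep $U$ fixed and put $\Pi^\varepsilon=\Pi_{NH+\ell+\varepsilon w}$. Its range is $e^{-\varepsilon w/2}$ times the range of $\Pi$. So, at $\varepsilon=0$,
$$
\partial_\varepsilon\Pi^\varepsilon=-\tfrac12\big((1-\Pi)w\Pi+\Pi w(1-\Pi)\big).
$$
Both terms have smooth kernels. By cyclicity of the trace, the contribution equals $-\pi\operatorname{Tr}(L\,\partial_\varepsilon\Pi^\varepsilon)$.

Formula (4.2) holds for $\Pi^\varepsilon$ if we replace $\xi_N$ by $\xi_N+\varepsilon\xi(w)$ and $X$ by $\ell+\varepsilon w+\Xi$. Regard $E_1$ as a function of $\xi$, and define $G(\xi)=\frac1{2\pi}\int_\Gamma E_1\beta^{-1}ds$. The contribution is then
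$$
-\frac18\int_\Gamma(X_n+\kappa-2Y)\frac{w_n}\beta\,ds-\pi\,\xi(w)\cdot\nabla G(\xi_N).
$$

**The bounded terms.** By (4.4), $w_n/\beta=-2(\dot\ell+V\kappa-2VY)$. Apart from the term with $G$, the remaining part of $\pi\dot F_N$ is therefore the integral over $\Gamma$ of
$$
-V(E_0+E_1)+\tfrac14(X_n+\kappa-2Y)(\dot\ell+V\kappa-2VY).
$$
Substitute $X=\ell+\Xi$ and the value of $d$. This expression becomes the sum of
$$
\begin{aligned}
&\text{(a)}\quad\tfrac12Y(2V\eta_n+V\kappa-\dot\ell),\\
&\text{(b)}\quad\tfrac18V\big((\ell_n+\kappa)^2-\kappa^2-2\mathcal S[\ell]\big)+\tfrac14(\ell_n+\kappa)\,\partial_t\ell,\\
&\text{(c)}\quad-\tfrac1{12}V\big((\eta_n+\kappa)^2-\kappa^2-2\mathcal S[\eta]\big),\\
&\text{(d)}\quad\tfrac14\Xi_n\,\partial_t\ell-\tfrac18V\sum_{j,k}\frac{\Theta_{jk}}\Theta\,\omega_{j,n}\omega_{k,n},\\
&\text{(e)}\quad V\big(\mathfrak s-c_0(\eta_n+\kappa)^2\big).
\end{aligned}
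$$
By (4.4) and (4.5), the integrals of (a), (b) and (c) are the derivatives of the three terms of $\pi\mathcal W$.

The series for $\Theta$ shows that its variation through $P$ is $\frac1{8\pi}\sum_{j,k}\Theta_{jk}\dot P_{jk}$. So, by (4.6), the integral of (d) is exactly the missing variation of $\pi\vartheta$ through $\xi(\ell)$ and $P$. The term (e) is the one that appears in the lemma. ∎

## 5. The density on the boundary

Throughout, $N\ge4$. The constants below depend on finitely many derivatives of the data, so all estimates are uniform in compact smooth families.

Let
$$
\mathcal D=2\bar\partial+N\bar\partial Q,\qquad\mathcal D^*=-2\partial+N\partial Q.
$$
Let $\mathcal B$ be the space of functions $fe^{-NQ/2}\in L^2(\Omega)$ with $f$ holomorphic in $\Omega$. It contains $\mathcal A$ as a closed subspace. Fix a collar $\mathcal C\subset\overline\Omega$ of $\Gamma$ on which $b$ is smooth and bounded below by a positive constant.

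Extend $g\in C^\infty(\Gamma)$ to a smooth function $v$ supported in $\mathcal C$. Let $\mathcal Rg$ be the orthogonal projection of $\mathcal D^*v$ onto $\mathcal B$. Define operators $M$ and $B$ on $\Gamma$ by
$$
Mg=\frac n{2\beta}\,\mathcal Rg\big|_\Gamma,\qquad\langle Bg,g\rangle=\sup_{0\ne\psi\in\mathcal A}\frac{|\langle n\psi/\beta,g\rangle|^2}{2\|\psi\|_\Omega^2}.
$$
Up to the factors $n/\beta$ and $1/2$, the kernel of $B$ is the reproducing kernel of $(\mathcal A,\|\cdot\|_\Omega)$. It is continuous, and
$$
\rho_N=2\beta^2B(\theta,\theta).\tag{5.1}
$$

We need three lemmas. The first relates $B$ to $M$ and $\Pi$.

**Lemma 5.1.** *The function $\mathcal Rg$ does not depend on $v$ and is smooth up to $\Gamma$. The operator $M$ is continuous on $C^\infty(\Gamma)$, and $2\langle Mg,h\rangle=\langle\mathcal Rg,\mathcal Rh\rangle_\Omega$. Let $\mathcal N$ be the space of smooth functions in $\ker\Pi$. Then*
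$$
\langle Bg,g\rangle=\inf_{h\in\mathcal N}\langle M(g+h),g+h\rangle,\qquad\langle Mh,h\rangle\ge c\sqrt N\,\|h\|^2\quad(h\in\mathcal N).
$$

Let $\Gamma'$ be a component of $\Gamma$, of $\theta$-length $\lambda$, and let $\Phi_s=Q_n/2$ on it. Put $g_p=e^{iN\Phi-ip\theta}$ on $\Gamma'$ and $g_p=0$ elsewhere. Here $p$ runs through the translate of $(2\pi/\lambda)\mathbb Z$ for which $g_p$ is single valued. These functions form an orthogonal basis of $L^2(\Gamma',d\theta)$. Since $Q_n=H_n+2\beta$,
$$
\mathsf Dg_p=(N-p)g_p.
$$
Write $Mg_p=a(\theta,p)g_p$ on $\Gamma'$, and let $\Lambda=(p^2+N)^{1/2}$.

**Lemma 5.2.** *There are functions $a_j(\theta,p,N)$, smooth for $N\ge0$ and $(p,N)\ne(0,0)$, that satisfy $a_j(\theta,cp,c^2N)=c^{1-j}a_j(\theta,p,N)$ for $c>0$ and have the following properties.*

1. *For every $J$, $a-\sum_{j<J}a_j=O(\Lambda^{1-J})$ on $\Gamma'$ and $Mg_p=O(\Lambda^{-J})$ on $\Gamma\setminus\Gamma'$. The same holds for all $\theta$-derivatives.*
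2. *For $p<0$, every $a_j$ vanishes to infinite order at $N=0$.*
3. *For $p\ge\sqrt N$, we have $a_0=p+Nq_0/p+O(N^2p^{-3})$ and $a_j=O(Np^{-1-j})$ for $j\ge1$. These estimates may be differentiated in $\theta$ and $p$.*

In particular, for fixed $N$ the function $a$ decreases rapidly as $p\to-\infty$. Put $\tilde a=a_0+a_1+a_2$. By the lemma and homogeneity,
$$
\sum_p|a-\tilde a|=O(N^{-1/2}),\qquad\int_{\mathbb R}|\partial_p^3\tilde a|\,dp=O(N^{-1/2}).\tag{5.2}
$$

**Lemma 5.3.** *With a suitable absolute constant $c_0$ in $E_0$,*
$$
\beta^2\operatorname{Re}\int_{-\infty}^N\tilde a\,dp=\frac{\beta^2N^2}2+\frac{Nb}2\log\frac{2\pi N\beta^2}b-\frac{\mathfrak c}2\sqrt{Nb}\,(\eta_n+\kappa)+E_0+O(N^{-1}).
$$

We postpone the proofs of these lemmas to Section 6.

*Proof of Lemma 4.1.* We use matrices in the normalized basis $g_p$, indexed by the component and by the eigenvalue $k=N-p$ of $\mathsf D$. Let $\langle k\rangle=1+|k|$. Write $K=\mathcal O(N^c)$ if
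$$
|K_{k'k}|\le C_jN^c\langle k\rangle^{-j}\langle k'\rangle^{-j}\quad\text{for all }j.
$$
Equivalently, the kernel of $K$ in the local gauges is $O(N^c)$ with all its derivatives.

Let $\Pi_0$ be the projection onto $k\ge0$. On $\Gamma'$ these eigenvalues are $(l+\epsilon)\mathsf h$, $l\ge0$, where $\mathsf h=2\pi/\lambda$ and $0\le\epsilon<1$. Summing a geometric series, we find that the kernel of $\Pi_0$ in the local gauge is $\frac i{2\pi(\delta+i0)}+\mathsf R_0$, where
$$
2\pi\mathsf R_0=-\mathsf h\mathrm B_1(\epsilon)-\tfrac i2\mathsf h^2\mathrm B_2(\epsilon)\,\delta+O(\delta^2)\tag{5.3}
$$
and $\mathrm B_j$ are the Bernoulli polynomials.

Thus $\Pi$ and $\Pi_0$ have the same singularity. In the local gauges, and up to constant phases, their kernels depend on $N$ only through $\xi_N$ modulo $\mathbb Z^{\mathsf g}$ and through $\epsilon$. These parameters stay in compact sets, so $\Pi-\Pi_0=\mathcal O(1)$.

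**The commutator.** Let $\mathsf E=M-N-L$. On $\Gamma'$ we have $\mathsf Eg_p=(a-p-q_0)g_p$. By Lemma 5.2, the factor $a-p-q_0$ is $O(\langle k\rangle/N)$ for $|k|\le N/2$ and $O(|k|)$ otherwise, with all $\theta$-derivatives. Hence
$$
|\mathsf E_{k'k}|\le C_jN^{-1}\langle k\rangle^2\langle k-k'\rangle^{-j}\quad\text{for all }j.
$$
Between different components this bound follows from Lemma 5.2(1), because $N+\langle k\rangle\le C\Lambda^2$.

If $k\ge0>k'$, then $|k-k'|=|k|+|k'|$. So $(1-\Pi_0)\mathsf E\Pi_0=\mathcal O(N^{-1})$, and likewise $(1-\Pi_0)L\Pi_0=\mathcal O(1)$. The products of $\Pi-\Pi_0$ with $\mathsf E$ and with $L$, in either order, are $\mathcal O(N^{-1})$ and $\mathcal O(1)$ respectively. The scalar $N$ commutes with $\Pi$. Therefore
$$
(1-\Pi)M\Pi=(1-\Pi)L\Pi+\mathcal O(N^{-1})=\mathcal O(1).\tag{5.4}
$$

**Replacing $B$ by $\Pi M\Pi$.** In the infimum of Lemma 5.1 we may replace $g$ by $\Pi g$. Thus
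$$
0\le\langle(\Pi M\Pi-B)g,g\rangle\le\sup_{h\in\mathcal N}\Big(2|\langle(1-\Pi)M\Pi g,h\rangle|-c\sqrt N\|h\|^2\Big)\le CN^{-1/2}\|g\|_{L^1}^2.
$$
The kernel of $\Pi M\Pi$ is smooth, because $a$ decreases rapidly as $p\to-\infty$. Letting $g$ tend to a point mass and using (5.4), we get
$$
B(\theta,\theta)=(M\Pi)(\theta,\theta)-\big[(1-\Pi)L\Pi\big](\theta,\theta)+O(N^{-1/2}).\tag{5.5}
$$

**The diagonal of $M\Pi$.** At $p=N$ we have
$$
\tilde a=N+q_0+O(N^{-1}),\qquad\partial_p\tilde a=1+O(N^{-1}),\qquad\partial_p^2\tilde a=O(N^{-1}).
$$
So (5.2) and the Euler–Maclaurin formula give
$$
2\pi(M\Pi_0)(\theta,\theta)=\mathsf h\sum_{p\le N}a=\int_{-\infty}^N\tilde a\,dp-(N+q_0)\mathsf h\mathrm B_1(\epsilon)+\tfrac12\mathsf h^2\mathrm B_2(\epsilon)+O(N^{-1/2}).
$$
By (5.3), the two Bernoulli terms add up to $2\pi[(N+L)\mathsf R_0](\theta,\theta)$. Moreover,
$$
M(\Pi-\Pi_0)=(N+L)(\Pi-\Pi_0)+\mathcal O(N^{-1}),
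$$
and $\Pi-\Pi_0$ has kernel $\mathsf R-\mathsf R_0$ near the diagonal. Adding the two contributions,
$$
2\pi(M\Pi)(\theta,\theta)=\int_{-\infty}^N\tilde a\,dp+2\pi\big[(N+L)\mathsf R\big](\theta,\theta)+O(N^{-1/2}).
$$
Take real parts and multiply by $\beta^2$. Then (5.1), (5.5), (4.2) and Lemma 5.3 give (4.3). ∎

## 6. The exterior problem

It remains to prove the three lemmas of Section 5.

### 6.1 Reduction to the boundary

*Proof of Lemma 5.1.* We have the pointwise identities
$$
|\mathcal D^*v|^2-|\mathcal Dv|^2=4\big(|\partial v|^2-|\bar\partial v|^2\big)-N\nabla Q\cdot\nabla|v|^2,\qquad2\bar\partial|v|^2=\bar v\,\mathcal Dv-v\,\overline{\mathcal D^*v}.
$$
Integrating the first gives
$$
\|\mathcal D^*v\|^2=\|\mathcal Dv\|^2+4N\int b|v|^2dm.\tag{6.1}
$$
Since $\nabla Q\in L^2_{\rm loc}$ and $b\in L^1_{\rm loc}$, mollification shows that (6.1) holds for every bounded, compactly supported $v\in H^1(\mathbb C)$. For such $v$, the second identity and the $W^{1,1}$ trace inequality give
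$$
\int_\Gamma|v|^2ds\le C\int_{\mathcal C}\big(|v|^2+|v||\mathcal Dv|+|v||\mathcal D^*v|\big)dm\le CN^{-1/2}\|\mathcal D^*v\|^2.\tag{6.2}
$$

**Regularity.** By Weyl's lemma, $\mathcal B$ is the orthogonal complement of $\mathcal D^*C_c^\infty(\Omega)$ in $L^2(\Omega)$. If $0\in\Omega$, we use here that a point is removable for square integrable holomorphic functions. Two extensions of $g$ differ by an element of $H_0^1(\mathcal C)$. So $\mathcal Rg$ is well defined, and
$$
\|\mathcal Rg\|_\Omega=\inf\{\|\mathcal D^*(v+v')\|_\Omega:v'\in C_c^\infty(\Omega)\}.\tag{6.3}
$$

Let $v_j$ be a minimizing sequence. By (6.1), it converges in $H^1(\mathcal C)$ to a function $v_\infty$ with zero trace on $\Gamma$. In $\mathcal C$ we have
$$
\mathcal Rg=\mathcal D^*(v+v_\infty),\qquad\mathcal D\mathcal D^*v_\infty=-\mathcal D\mathcal D^*v.
$$
By (6.1) and orthogonality,
$$
cN\|v_\infty\|_{\mathcal C}^2\le\lim_j\|\mathcal D^*v_j\|^2=-\langle\mathcal D\mathcal D^*v,v_\infty\rangle_{\mathcal C}.
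$$
So $\|v_\infty\|_{\mathcal C}\le C\|\mathcal D\mathcal D^*v\|$.

On $\mathcal C$, the operator $\mathcal D\mathcal D^*$ is $-\Delta$ plus smooth lower order terms that are polynomial in $N$. Boundary regularity for the Dirichlet problem shows that $v_\infty$ is smooth up to $\Gamma$. It also gives, for some exponents $c_k$,
$$
\Big\|Mg-\frac n{2\beta}\mathcal D^*v\Big\|_{C^k(\Gamma)}\le C_kN^{c_k}\|\mathcal D\mathcal D^*v\|_{H^{k+1}(\mathcal C)}.\tag{6.4}
$$
In particular $M$ is continuous. If $\psi\in\mathcal B$ is smooth up to $\Gamma$, Green's formula gives
$$
\langle n\psi/\beta,g\rangle=\langle\psi,\mathcal D^*v\rangle_\Omega=\langle\psi,\mathcal Rg\rangle_\Omega.\tag{6.5}
$$
This yields $2\langle Mg,h\rangle=\langle\mathcal Rg,\mathcal Rh\rangle_\Omega$.

**Lower bound.** A smooth function $h$ lies in $\mathcal N$ exactly when $\oint_\Gamma f\bar he^{-NQ/2}dz=0$ for all $f\in A^\infty(U)$. By Cauchy's theorem and the Plemelj formula, this means that $h=\bar fe^{NQ/2}$ for some $f\in A^\infty(U)$.

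The same expression extends $h$ to $U$, and $\mathcal D^*$ annihilates the extension. Glue it to any competitor in (6.3) and apply (6.2). This gives $\|\mathcal Rh\|_\Omega^2\ge c\sqrt N\|h\|^2$.

**Formula for $B$.** We claim that $\mathcal A$ is the orthogonal complement of $\mathcal R\mathcal N$ in $\mathcal B$. One inclusion follows from (6.5).

For the other, let $\psi=fe^{-NQ/2}\in\mathcal B$ be orthogonal to $\mathcal R\mathcal N$. The distribution $\mathcal T=\bar\partial(\mathbf 1_\Omega f)$ is supported on $\Gamma$. For smooth $\phi$ supported near $\Gamma$,
$$
2\mathcal T(\phi)=-2\int_\Omega f\,\bar\partial\phi\,dm=\big\langle\psi,\mathcal D^*(\bar\phi e^{NQ/2})\big\rangle_\Omega.
$$
This vanishes if $\phi(z)=1/(\zeta-z)$ near $\Gamma$ with $\zeta\in\Omega$, because then $\bar\phi e^{NQ/2}|_\Gamma\in\mathcal N$. Hence $\mathcal T*\frac1{\pi z}$ vanishes on $\Omega$. So $\mathbf 1_\Omega f-\mathcal T*\frac1{\pi z}$ is an entire extension of $f$, which proves the claim.

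By (6.5), $2\langle Bg,g\rangle$ is the squared norm of the projection of $\mathcal Rg$ onto $\mathcal A$. By the claim, it equals $\inf_{h\in\mathcal N}\|\mathcal R(g+h)\|_\Omega^2$. ∎

### 6.2 The local expansion

The next proof works for any positive smooth function $\beta$ on $\Gamma$, with $\theta$, $M$, $g_p$ and $q_0$ defined accordingly. We use this freedom in Section 6.3.

*Proof of Lemma 5.2.* **Coordinates.** Call a function flat if it vanishes to infinite order at $x=0$. By Borel's lemma, the collar of $\Gamma'$ has a parametrization $Z(x,\theta)$, $x\ge0$, that extends the parametrization of $\Gamma'$ and for which $(\partial_x+i\partial_\theta)Z$ is flat. On $\Gamma'$ we have $Z_x=n/\beta$.

Extend $\Phi$ by $\Phi_x=-Q_\theta/2$, and put $W=Q_x/2-\Phi_\theta$. Then $W(0,\theta)=0$, and $W_x-2b|Z_x|^2$ is flat. Let
$$
\mathsf A=p+NW-D_\theta.
$$
Up to terms with flat coefficients, conjugation by $e^{iN\Phi-ip\theta}$ turns $Z_x\mathcal D^*$ into $-\partial_x+\mathsf A$. It turns $|Z_x|^2\mathcal D\mathcal D^*$ into
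$$
\mathsf P=(\partial_x+\mathsf A)(-\partial_x+\mathsf A)=-\partial_x^2+\mathsf A^2+NW_x.
$$

Put $q_j=\partial_x^j(b|Z_x|^2)|_{x=0}$, which agrees with the earlier definition of $q_0$. Give $x,\partial_x,p,N,D_\theta$ the weights $-1,1,1,2,0$. The Taylor series of $\mathsf A$ splits into terms $\mathsf A_j$ of weight $1-j$:
$$
\mathsf A_0=p+2Nq_0x,\qquad\mathsf A_1=Nq_1x^2-D_\theta,\qquad\mathsf A_j=\frac{2Nq_jx^{j+1}}{(j+1)!}\quad(j\ge2).
$$
Accordingly $\mathsf P\sim\sum_j\mathsf P_j$, where $\mathsf P_j$ has weight $2-j$ and $\mathsf P_0=-\partial_x^2+\mathsf A_0^2+2Nq_0$.

**The model equations.** On $x\ge0$ we seek decaying solutions of
$$
\mathsf P_0y_0=0,\quad y_0(0)=1;\qquad\mathsf P_0y_j=-\sum_{i=1}^j\mathsf P_iy_{j-i},\quad y_j(0)=0\quad(j\ge1).\tag{6.6}
$$
On compact subsets of $\{N\ge0,\ (p,N)\ne(0,0)\}$ we have
$$
\mathsf A_0^2+2Nq_0\ge\frac c{1+x}.
$$
This is clear when $N$ is bounded below. Otherwise $|p|$ is bounded below, and either $|\mathsf A_0|\ge|p|/2$ or $2Nq_0x\ge|p|/2$.

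Consequently, for each $k$ and all large $R$, we have $\mathsf P_0(R+x)^{-k}\ge\frac c2(R+x)^{-k-1}$. Solve on $[0,x_1]$ with zero data at $x_1$, apply the maximum principle, and let $x_1\to\infty$. For a rapidly decreasing right side, this gives a unique decaying solution $y$, and
$$
\sup_x(1+x)^k|y|\le C_k\Big(|y(0)|+\sup_x(1+x)^{k+1}|\mathsf P_0y|\Big).
$$
The equation then bounds the $x$-derivatives. The potential is a polynomial in $x$ with smooth coefficients, so the same estimate applies to difference quotients in the parameters.

Hence each $y_j$ is a Schwartz function of $x\ge0$ that depends smoothly on $(\theta,p,N)$, including at $N=0$. By uniqueness,
$$
y_j(x,\theta,p,N)=\Lambda^{-j}y_j(\Lambda x,\theta,p/\Lambda,N/\Lambda^2).\tag{6.7}
$$
Define
$$
\phi_j=-\partial_xy_j+\sum_{i=0}^j\mathsf A_iy_{j-i},\qquad a_j=\tfrac12\phi_j\big|_{x=0}.
$$
These functions $a_j$ have the stated smoothness and homogeneity.

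**Part 1.** Let $v$ be $e^{iN\Phi-ip\theta}\sum_{j<J}y_j$, multiplied by a fixed cutoff that equals $1$ near $x=0$. By (6.6) and (6.7), $\mathcal D\mathcal D^*v=O(\Lambda^{2-J})$, and each derivative costs at most a factor $\Lambda^2$. Since $N\le\Lambda^2$, estimate (6.4) gives part 1 up to a power of $\Lambda$ that does not depend on $J$. Taking more terms, and using $a_j=O(\Lambda^{1-j})$, removes this loss.

**Part 2.** Equations (6.6) say that
$$
(\partial_x+\mathsf A_0)\phi_j=-\sum_{i=1}^j\mathsf A_i\phi_{j-i}.
$$
Suppose that some $\partial_N^l\phi_j|_{N=0}$ is not identically zero for $p<0$. Take $j$ least, and then $l$ least. This function is annihilated by $\partial_x+p$ and decays in $x$, which is impossible for $p<0$.

**Part 3.** For $p>0$ and $N=0$ we have $y_0=e^{-px}$ and $y_j=0$ for $j\ge1$. Smoothness and homogeneity give the bounds on $a_j$ for $j\ge1$.

If $N>0$ or $p>0$, the equations $(\partial_x+\mathsf A_0)\phi_0=0$ and $(y_0\phi_0)_x=-\phi_0^2$ give
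$$
\phi_0=2a_0e^{-px-Nq_0x^2},\qquad\frac1{2a_0}=\int_0^\infty e^{-2px-2Nq_0x^2}dx.\tag{6.8}
$$
Expanding the integral in $N$ gives the formula for $a_0$. ∎

### 6.3 Computation of the integrals

*Proof of Lemma 5.3.* Put
$$
t=\frac p{\sqrt{Nq_0}},\qquad\mathsf m(t)=\int_0^\infty e^{-ty-y^2/2}dy.
$$
Then $\mathsf m'=t\mathsf m-1$ and $1/\mathsf m=-(\log\Psi)'$. The endpoint $p=N$ corresponds to $t=\beta\sqrt{N/b}$.

**The term $a_0$.** By (6.8), $a_0=\sqrt{Nq_0}/\mathsf m(t)$. Its primitive is $-Nq_0\log\Psi(t)$. As $t\to\infty$,
$$
-\log\Psi(t)=\tfrac12t^2+\log(t\sqrt{2\pi})+t^{-2}+O(t^{-4}).
$$
Hence
$$
\beta^2\int_{-\infty}^Na_0\,dp=\frac{\beta^2N^2}2+\frac{Nb}2\log\frac{2\pi N\beta^2}b+Y^2+O(N^{-1}).\tag{6.9}
$$

**The term $a_1$.** Multiplying the equation for $y_1$ by $y_0$ and integrating gives $2a_1=\int_0^\infty y_0\mathsf P_1y_0\,dx$. Since $y_0$ is real, the terms containing $D_\theta$ are purely imaginary. Two integrations by parts give
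$$
\operatorname{Re}a_1=Nq_1\int_0^\infty x^2y_0\phi_0\,dx=\frac{Nq_1}3\int_0^\infty x^3\phi_0^2\,dx=-\frac{q_1}{12q_0}\,\frac{\mathsf m'''(t)}{\mathsf m(t)^2}.
$$
On $\Gamma'$ we have $\partial_x\log|Z_x|=\partial_\theta\arg Z_x=\kappa/\beta$. Therefore
$$
q_1/q_0=2(\eta_n+\kappa)/\beta.\tag{6.10}
$$

The primitive of $-\mathsf m'''/\mathsf m^2$ that vanishes at $-\infty$ is
$$
\frac{t^2+2}{\mathsf m(t)}+3t\log\Psi(t)-3\int_{-\infty}^t\log\Psi(y)\,dy.
$$
It tends to $-3\mathfrak c$ as $t\to\infty$, while $-\mathsf m'''/\mathsf m^2=6t^{-2}+O(t^{-4})$. Thus
$$
\beta^2\operatorname{Re}\int_{-\infty}^Na_1\,dp=-\Big(\frac{\mathfrak c}2\sqrt{Nb}+Y\Big)(\eta_n+\kappa)+O(N^{-1}).\tag{6.11}
$$

**The term $a_2$.** By Lemma 5.2, the integral $I=\operatorname{Re}\int_{\mathbb R}a_2\,dp$ converges and does not depend on $N$. The part with $p>N$ is $O(N^{-1})$. We claim that
$$
\beta^2I-\tfrac16\mathcal S[\log\beta]\tag{6.12}
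$$
is the same for every positive smooth function $\beta$ on $\Gamma$.

The form $\langle Mg,h\rangle=\frac12\langle\mathcal Rg,\mathcal Rh\rangle_\Omega$ does not depend on $\beta$. Neither does $\Phi|_\Gamma$. Computing the kernel of this form with respect to arclength, we see that
$$
\mathcal K(s,s')=\beta(s)\beta(s')\operatorname{Re}\Big(\frac{2\pi}\lambda\sum_pa(\theta,p)e^{-ip\delta}\Big)
$$
does not depend on $\beta$.

By (5.2), replacing $a$ by $\tilde a$ changes $\mathcal K$ by $O(N^{-1/2})$. Also by (5.2), the Fourier transform of $\tilde a$ at a point $y\ne0$ is $O(N^{-1/2}|y|^{-3})$. So, for small $\delta\ne0$, Poisson summation replaces the sum by the Fourier transform at $\delta$, with a further error $O(N^{-1/2})$.

The function $\tilde a-p\mathbf 1_{p>0}-Nq_0p^{-1}\mathbf 1_{p>1}$ is integrable. Let $I_N$ be the real part of its integral. The computations for $a_0$ and $a_1$ give
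$$
\beta^2I_N=\frac{Nb}2\log\frac{2\pi\beta^2}{Nb}-\frac{\mathfrak c}2\sqrt{Nb}\,(\eta_n+\kappa)+\beta^2I.
$$
The Fourier transforms of the two subtracted terms have real parts $-\delta^{-2}$ and $-Nq_0(\log|\delta|+\gamma_E)+o(1)$, where $\gamma_E$ is Euler's constant. By (2.1), as $s'\to s$ with $N$ fixed,
$$
\mathcal K(s,s')+\frac1{(s-s')^2}+Nb\big(\log|s-s'|+\gamma_E\big)=\beta^2I_N-Nb\log\beta-\tfrac16\mathcal S[\log\beta]+O(N^{-1/2})+o(1).
$$
The left side does not depend on $\beta$, and neither do the growing terms on the right. Compare two choices of $\beta$, let $s'\to s$, and then let $N\to\infty$. This proves the claim.

We now evaluate (6.12) for $\beta=\sqrt b$, so that $q_0=1$. The function $\log(b|Z_x|^2)$ vanishes on $x=0$. Its Laplacian is flat, because $\log b$ is harmonic. So its second $x$-derivative vanishes on $x=0$, which means that $q_2=q_1^2$.

Equations (6.6) now show that $y_0$ does not depend on $\theta$, and that
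$$
y_1=q_1\hat y_1,\qquad y_2=q_1^2\hat y_2+i(\partial_\theta q_1)\hat y_3.
$$
Here $\hat y_1,\hat y_2,\hat y_3$ are real functions of $(x,p,N)$ that depend on neither $U$ nor $\alpha$. Thus $I$ is an absolute constant times $q_1^2$. By (6.10),
$$
\beta^2I=\big(\tfrac1{12}+c_0\big)(\eta_n+\kappa)^2\qquad\text{when }\beta=\sqrt b,
$$
and this defines the absolute constant $c_0$.

Returning to $\beta=-u_n/2$, the claim gives
$$
\beta^2I=\big(\tfrac1{12}+c_0\big)(\eta_n+\kappa)^2+\tfrac16\big(\mathcal S[\ell]-\mathcal S[\eta]\big).
$$
Adding this to (6.9) and (6.11) proves the lemma. ∎
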